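# The Space Complexity of Streaming Pattern Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Porat and Porat showed in 2009 that a pattern of length $m$ can be matched against a stream of length $n$ in $O(\log m\log n)$ bits, with high probability. The known lower bound was $\Omega(\log n)$. We show that neither bound is tight. For $2m\le n\le 2^{\operatorname{polylog} m}$, the space complexity is
$$\Theta\!\left(\frac{\log m\,\log n}{\log\log n}\right)\text{ bits.}$$
We also remove the logarithmic gap in the bounds of Gawrychowski, Merkurev, Shur and Uznański for approximating the longest palindrome in a stream.

## 1. Introduction

In streaming pattern matching, an algorithm receives a pattern $P$ of length $m$ and then a text $T$ of length $n\ge m$, one symbol at a time. After each text symbol it must say whether the last $m$ symbols equal $P$. All stored information counts as space, including information about $P$. We assume that $m$ and $n$ are known and that the alphabet has size $n^{O(1)}$. Logarithms are binary.

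### Previous results

Porat and Porat [PP09] solved the problem with high probability in $O(\log m\log n)$ bits. Ergün, Jowhari and Sağlam [EJS10] obtained the same bound without offline preprocessing. Breslauer and Galil [BG14] obtained it in real time. These algorithms underlie much of the later work on strings in streams, such as [CKP19].

To our knowledge, this space bound has never been improved. The best lower bound has been the logarithmic one inherited from equality testing; see also [CJPS13]. In particular, it was not known whether a constant number of machine words suffices.

A similar gap appears for the longest palindrome. Improving on [BEMS14], Gawrychowski, Merkurev, Shur and Uznański [GMSU16] proved bounds of $O(M\log n)$ and $\Omega(M\log\min\{q,M\})$ bits over an alphabet of size $q$. Here $M=n/E$ for additive error $E$, and $M=\log n/\log(1+\varepsilon)$ for approximation factor $1+\varepsilon$.

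### New results

**Theorem 1.** Fix $c>1$ and let $2m\le n\le 2^{(\log m)^c}$. The space complexity of streaming pattern matching with error probability $1/n$ is $\Theta(\log m\log n/\log\log n)$ bits.

This follows from the next two theorems.

**Theorem 2 (lower bound).** Let $m$ be sufficiently large. The following hold over the binary alphabet, even with unrestricted preprocessing of $P$, unlimited time and free public randomness.

(a) Let $n\ge 2m$, $\delta\le 2^{-16}$ and $\lambda=\lceil\log(1/\delta)\rceil\le m^{1/4}$. If each individual answer is wrong with probability at most $\delta$, then the algorithm uses
$$\Omega\!\left(\frac{\lambda\log m}{\log(\lambda\log m)}\right)\text{ bits.}$$

(b) Fix $\varepsilon>0$ and let $m^{1+\varepsilon}\le n\le 2^{m^{1/4}}$. If all answers are simultaneously correct with probability at least $2/3$, then the algorithm uses $\Omega(\log m\log n/\log\log n)$ bits.

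**Theorem 3 (upper bound).** For every constant $c$ there is an algorithm that reads $P$ once and then $T$ once, using $O(\log m\log n/\log\log m)$ bits and $\operatorname{polylog} n$ time per symbol. All its answers are correct with probability at least $1-n^{-c}$.

For palindromes we prove the following.

**Theorem 4.** Let $2\le q\le n^{O(1)}$. With error probability $1/n$, the space complexity of approximating the length of the longest palindrome in a stream is

- $\Theta(\min\{n\log q,\ (n/E)\log n\})$ bits for additive error $1\le E\le 0.99n$;
- $\Theta(\log^2 n/\log(1+\varepsilon))$ bits for factor $1+\varepsilon$, where $n^{-0.98}\le\varepsilon\le n^{0.49}$.

Thus a constant-factor approximation of the longest palindrome needs asymptotically more space than exact pattern matching.

### Borrowed tools

The lower bounds build on small-error augmented indexing [JW13] and the average-encoding argument [KNTZ01]. The algorithm uses Karp–Rabin fingerprints [KR87], a cascade of prefixes as in [PP09], return words [D98], and syndrome sketches like those in [CKP19].

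We use standard facts from information theory, including this consequence of data processing. For distributions $\nu,\nu'$ and any event $A$,
$$\mathrm{KL}(\nu\|\nu')\ \ge\ \nu(A)\log\frac1{\nu'(A)}-1. \tag{1}$$

Sections 2, 3 and 4 are independent and reuse some letters.

## 2. The lower bound

We build a text containing a false start of the pattern at each of $k$ scales. The pattern itself consists of identically distributed false starts, so the algorithm cannot yet tell that they are false. It must therefore keep $\Omega(\lambda)$ bits about each. The main difficulty is to show that these amounts add up, which is the role of Lemma 6.

An algorithm has public coins $\omega$ and at most $2^s$ states. Its initial state is an arbitrary function of $(\omega,P)$. Each transition and answer is an arbitrary function of $\omega$, the position, the state and the next symbol.

We may assume $s\le\lambda\log m$. Put $B=8\lceil\lambda\log m\rceil$, so that $s/B\le 1/8$. Let $k$ be the largest integer with $\lambda(2B^2)^k\le m/4$. Since $\lambda\le m^{1/4}$, we have $k\ge1$ and
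$$k=\Omega\big(\log m/\log(\lambda\log m)\big).$$

### 2.1 The hard distribution

We define random strings $P_i$, together with distributions $\mathcal N_i$ determined by $P_i$. Let $P_0$ be empty and let $\mathcal N_0$ be uniform on $\{0,1\}^\lambda$. For $i=1,\dots,k$:

- Given $P_{i-1}$, draw $D_{i,1},\dots,D_{i,B}$ independently from $\mathcal N_{i-1}$. Put
$$P_i=P_{i-1}D_{i,1}\cdots D_{i,B},\qquad P_{i,t}=P_{i-1}D_{i,1}\cdots D_{i,t-1}.$$
- Given $P_i$, a sample of $\mathcal N_i$ is
$$W\;P_{i,1}Y_1\;P_{i,2}Y_2\cdots P_{i,B}Y_B.$$
Here $W$ is a fresh uniform $\lambda$-bit string, and the *children* $Y_t$ are fresh independent samples of $\mathcal N_{i-1}$.

All lengths are deterministic. By induction, $P_i$ and the samples of $\mathcal N_i$ have length at most $\lambda(2B^2)^i$. The pattern $P$ is $P_k$ padded with zeros to length $m$.

Draw $Z\sim\mathcal N_k$. Given $P$, each symbol of $Z$ is either fixed or a fresh uniform bit. In particular, **the symbols of $Z$ are independent given $P$**.

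Independently draw a uniform path $\mathbf t=(t_k,\dots,t_1)\in[B]^k$. Let $Z_k=Z$, and let $Z_{i-1}$ be child number $t_i$ of $Z_i$. The *cut* is the position of $Z$ at which $Z_0$ ends. Let $X_i$ be the part of $Z_i$ up to the cut, and write $X_i=W_iV_i$ with $|W_i|=\lambda$. Then $X_{i-1}$ is a suffix of $V_i$, where $X_{-1}$ is empty.

A **random test** is the following text. Choose $i\in[k]$ uniformly. Let $W^*V^*$ be the prefix of $D_{i,t_i}$ of length $|X_{i-1}|$, with $|W^*|=\lambda$, and write
$$P=P_{i,t_i}W^*V^*P'.$$
With probability $1/2$ let $W'=W^*$, and otherwise let $W'$ be a fresh uniform $\lambda$-bit string. The test is
$$(\text{the part of $Z$ before $Z_{i-1}$})\;\,W'\,V^*P'.$$
Its length is at most $2m$. The part of $Z$ before $Z_{i-1}$ ends with $P_{i,t_i}$, so the test ends with $P$ exactly when $W'=W^*$.

**Proposition 5.** Suppose that an event $\mathcal E$, determined by $(\omega,P)$, satisfies $\Pr[\mathcal E]\ge 2/3$ and
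$$\Pr[\mathcal E\text{ holds and the last answer on a random test is wrong}]\le\delta.$$
Then $s\ge k\lambda/32$.

### 2.2 Proof of Proposition 5

Run the algorithm on $Z$. Let $\mu$ be its state at the cut, and put $C=(\omega,\mathbf t,P)$. By the chain rule,
$$s\ \ge\ \sum_{i=1}^k I(\mu;X_{i-1}\mid X_{i-2},C)\ \ge\ \sum_{i=1}^k I(\mu;W_{i-1}\mid V_{i-1},C). \tag{2}$$

Fix $i$. Write $X=WV$ for $X_{i-1}=W_{i-1}V_{i-1}$, and let $\sigma$ be the state just before $Z_i$ is read. We first show that conditioning on $\sigma$ is almost free. The reason is that information about $\sigma$ can be forgotten only once.

**Lemma 6.** $I(\mu;W\mid V,C)\ge I(\mu;W\mid V,\sigma,C)-s/B$.

*Proof.* Fix $t_k,\dots,t_{i+1}$. This fixes the location of $Z_i$, and $\sigma$ does not depend on the rest of $\mathbf t$. Let $\mu_x$ be the state after $x$ symbols of $Z$. From the position of $\sigma$ onward, define
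$$g(x)=I(\sigma;\mu_x\mid\omega,P).$$
Given $(\omega,P)$, the symbols of $Z$ are independent, so the states form a Markov chain. Hence $g$ is nonincreasing, with values in $[0,s]$.

Let child $t$ of $Z_i$ occupy positions $(a_t,b_t]$. Now fix the rest of $\mathbf t$, with $t_i=t$ and the cut at $x\in(a_t,b_t]$. Given $(\omega,P)$, the state $\mu$ is a function of $(\mu_{a_t},X)$, and $X$ is independent of $(\sigma,\mu_{a_t})$. Therefore
$$I(\sigma;X\mid\mu,\omega,P)=I(\sigma;X,\mu\mid\omega,P)-g(x)\le g(a_t)-g(b_t).$$
The right-hand sides sum to at most $s$ over $t\in[B]$. Averaging over $\mathbf t$ gives $I(\sigma;X\mid\mu,C)\le s/B$. Finally,
$$I(\mu;W\mid V,\sigma,C)\le I(\mu,\sigma;W\mid V,C)=I(\mu;W\mid V,C)+I(\sigma;W\mid\mu,V,C),$$
and the last term is at most $I(\sigma;X\mid\mu,C)$. ∎

Let $R=(\omega,\mathbf t,P_{i,t_i},\sigma)$, and let $G$ be the part of $Z_i$ before $Z_{i-1}$. Given $(C,\sigma)$, the strings $G,W,V$ are independent, $W$ is uniform, and the laws of $G$ and $V$ are determined by $(\mathbf t,P_{i,t_i})$.

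Let $\nu_{R,w,v}$ be the law of the state reached from $\sigma$ by reading $Gwv$, where only $G$ is random. Let $\bar\nu_{R,v}$ be its average over uniform $w$. Define
$$\kappa(R,w,v)=\mathrm{KL}(\nu_{R,w,v}\,\|\,\bar\nu_{R,v})\ \ge 0.$$
This quantity depends on $P$ only through $R$. By the definition of mutual information,
$$I(\mu;W\mid V,\sigma,C)=\mathbb E\,\kappa(R,W,V). \tag{3}$$

Next we replace the fresh continuation $WV$ by the true continuation $W^*V^*$.

**Lemma 7.** The laws of $(R,W,V)$ and $(R,W^*,V^*)$ are at total variation distance at most $1/4$.

*Proof.* Condition on $(\omega,\mathbf t,P_{i,t_i})$. Both $WV$ and $W^*V^*$ are prefixes, of the same length, of a sample of $\mathcal N_{i-1}$. Moreover, $WV$ is independent of $\sigma$. So the divergence of the starred law from the unstarred law is
$$I(\sigma;W^*V^*\mid\omega,\mathbf t,P_{i,t_i})\le I(\sigma;D_{i,t_i}\mid\omega,\mathbf t,P_{i,t_i}).$$
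The state $\sigma$ does not depend on $t_i,\dots,t_1$. For fixed $t_k,\dots,t_{i+1}$, the chain rule gives
$$\sum_{t=1}^B I(\sigma;D_{i,t}\mid\omega,P_{i,t})\le s.$$
The divergence is thus at most $s/B\le1/8$, and Pinsker's inequality finishes the proof. ∎

Now let $i$ be uniform in $[k]$. Let $A$ be the set of states at the cut from which reading $P'$ ends with the answer "yes". This set is determined by $(i,C)$. Put
$$p=\nu_{R,W^*,V^*}(A),\qquad p'=\bar\nu_{R,V^*}(A).$$
Given $(i,C,\sigma)$, these are the probabilities of "yes" in the two branches of the test. A uniform $W'$ equals $W^*$ with probability $2^{-\lambda}\le\delta$, so the hypothesis gives
$$\mathbb E\big[\mathbf 1_{\mathcal E}\,(1-p+p')\big]\le3\delta.$$

By Markov's inequality, $1-p+p'\le18\delta$ with probability at least $2/3-1/6=1/2$. In that case (1) and $\lambda\ge16$ give
$$\kappa(R,W^*,V^*)\ge\tfrac12(\lambda-6)-1\ge\lambda/4.$$
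By Lemma 7, $\kappa(R,W,V)\ge\lambda/4$ with probability at least $1/4$. Hence the average of (3) over $i$ is at least $\lambda/16$. Together with (2) and Lemma 6, this yields
$$s\ge k\,(\lambda/16-1/8)\ge k\lambda/32.\qquad∎$$

### 2.3 Proof of Theorem 2

For (a), apply Proposition 5 with $\mathcal E$ the sure event.

For (b), let $J=\lfloor n/(2m)\rfloor$ and $\delta=1/(3J)$. Then $\lambda=\Theta(\log n)$ and $\lambda\le m^{1/4}$. Given $P$, concatenate $J$ independent tests, each padded with zeros to length $2m$.

Define a new algorithm as follows. It picks $j\in[J]$ uniformly and simulates the first $j-1$ tests during preprocessing. It then treats its own input as test $j$. The index $j$ and the random bits used to generate the earlier tests are independent of $P$, and become part of its public coins.

Let $\mathcal E$ be the event that the simulated answers are all correct, so $\Pr[\mathcal E]\ge2/3$. The first error falls in test $j$ with probability at most $1/(3J)=\delta$. Proposition 5 now gives the bound. ∎

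## 3. The algorithm

We use $O(\log m/\log\log m)$ prefixes of $P$. Passing from one prefix to the next requires recognizing about $M$ different substrings, where $M$ is a small power of $\log m$. We cannot afford a full fingerprint for each substring, so we store hashes that are $M$ times shorter. These hashes occasionally err. We record the errors in a syndrome shared by many levels, and decode it before reporting a match.

### 3.1 Parameters and tools

Assume that $m$ is large, since otherwise we can store the pattern and the window. A *word* is $O(\log n)$ bits. For a large constant $C$, put
$$M=\lceil(\log m)^{1/5}\rceil\ge 4,\qquad K=\lceil(\log m)^{1/2}\rceil,\qquad b=\lceil C\log n/M\rceil.$$
Then $K=o(b)$ and $Mb=O(\log n)$. Let $\mathbb F$ be a field of characteristic 2 with $n^C\le|\mathbb F|\le n^{O(1)}$.

**Fingerprints.** Identify letters with nonzero elements of $\mathbb F$, and choose $\rho\in\mathbb F$ uniformly. Let $\phi$ map the empty string to $0$, and let $\phi(Xa)=\rho\,\phi(X)+a$ for a letter $a$. Distinct strings give distinct polynomials in $\rho$. So $\phi$ is injective on the substrings of $P$ and $T$, except with probability $O(n^5/|\mathbb F|)$. From now on we fix such a $\rho$.

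**Short hashes.** A short hash is a random map from $\mathbb F$ to $O(b)$ bits. It is described by $O(b)$ bits, and any two distinct elements collide with probability at most $2^{-b}$. For example, split the argument into $2b$-bit coefficients and evaluate that polynomial at a random point of $\mathrm{GF}(2^{2b})$.

**Syndromes.** For $\alpha\ne0$ let $\mathbf v(\alpha)=(\alpha,\alpha^2,\dots,\alpha^{2D})$. From a sum $\sum_\alpha e_\alpha\mathbf v(\alpha)$ with at most $D$ nonzero coefficients, one can recover the set $\{\alpha:e_\alpha\neq0\}$. This is Reed–Solomon decoding, by the Berlekamp–Massey algorithm [M69] and root finding [B70]. It takes $O(D)$ words and $\operatorname{poly}(D,\log n)$ time.

### 3.2 A hierarchy of prefixes

An *end* of $Q$ in a string $U$ is a position $e\ge0$ such that $Q$ is a suffix of $U[1..e]$. The *$Q$-pieces* of $U$ are the substrings $U(e'..e]$ between consecutive ends $e'<e$ of $Q$. A *run* in a sequence is a maximal stretch of equal terms.

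Let $Q_0$ be empty. Given the prefix $Q_j$, consider the sequence of $Q_j$-pieces of $P$.

- If it has more than $M$ runs, let $\Delta_j$ be its shortest prefix with $M+1$ runs.
- Otherwise let $\Delta_j$ be the whole sequence, and put $H=j$.

In both cases $Q_{j+1}$ is $Q_j$ followed by the terms of $\Delta_j$. The construction stops at $Q_{H+1}$. The distinct terms of $\Delta_j$ are the *tokens of level $j$*. There are at most $M+1$ of them, and we regard tokens of different levels as different.

The string $Q_j$ is both a prefix and a suffix of $Q_{j+1}$, and the $Q_j$-pieces of $Q_{j+1}$ form $\Delta_j$. This gives the following rule.

> **Parsing rule.** A position $e$ is an end of $Q_{j+1}$ in $U$ if and only if it is an end of $Q_j$ and the sequence of $Q_j$-pieces of $U[1..e]$ ends with $\Delta_j$.

**Lemma 8.**

(i) $|Q_{j+1}|\ge(1+M/4)|Q_j|$ for $j<H$. Hence $H=O(\log m/\log\log m)$.

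(ii) For $1\le j\le H$, a string of length at most $2^K|Q_j|$ contains at most $N^*=(M+1)2^{K+1}$ ends of $Q_j$.

*Proof.* (i) For $j=0$ the claim is trivial, and $|Q_1|\ge1$. For $j\ge1$, let $p$ be the least period of $Q_j$. Suppose two consecutive occurrences of $Q_j$ are at distance $d\le|Q_j|/2$. Then $p\le d$, and the occurrences overlap in at least $p$ letters. Their union therefore has period $p$, which forces $d=p$.

So the only possible piece of length at most $|Q_j|/2$ is the length-$p$ suffix of $Q_j$. Of any two adjacent runs of $\Delta_j$, one must consist of longer pieces. Hence $\Delta_j$ has at least $M/2$ terms longer than $|Q_j|/2$.

(ii) Call a $Q_{j-1}$-piece *new* if it differs from the preceding piece. The last run of $\Delta_{j-1}$ has length one, so every end of $Q_j$ ends a new piece.

Let $\ell=|Q_j|-|Q_{j-1}|\ge|Q_j|/2$. If $e$ is an end of $Q_j$, then the pieces ending in $(e-\ell,e]$ are the terms of $\Delta_{j-1}$, and at most $M+1$ of them are new. Thus any $\ell$ consecutive positions contain at most $M+1$ ends of $Q_j$. ∎

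**Exact steps.** Given the ends of $Q_j$ online, we can report the ends of $Q_{j+1}$ online in $O(M)$ words. We store the run-length encoded fingerprints of $\Delta_j$, the last $M+1$ runs of piece fingerprints, and the fingerprint of the text since the last end of $Q_j$. Then we apply the parsing rule. We call this the *exact step* for level $j$.

**The tail.** Write $P=Q_{H+1}F$. Position $|Q_{H+1}|$ is the last end of $Q_H$ in $P$, so it is the only end of $Q_{H+1}$ in $P$. Hence $P$ ends at the current position exactly when the text since the latest end of $Q_{H+1}$ equals $F$. Checking this takes $O(1)$ words.

**Blocks.** For $1\le j\le H$, the *class* of $Q_j$ is $\lfloor(\log|Q_j|)/K\rfloor$. If $Q_u,\dots,Q_v$ are the prefixes in one class and $u<v$, then levels $u,\dots,v-1$ form a *block*. A block has at most $K$ levels. Only $O(\log m/K)$ levels lie outside blocks, and we use exact steps for those.

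**Proposition 9.** For a block, given the ends of $Q_u$ online, one can report the ends of $Q_v$ online in $O(v-u+M^2)$ words. The error probability is $n^{-C/2+O(1)}$.

The total space is then
$$O(H+M^2\log m/K)=O(\log m/\log\log m)\text{ words},$$
as Theorem 3 requires. Sections 3.3–3.5 prove Proposition 9. Section 3.6 computes the stored data in one pass over $P$.

### 3.3 A filter with short names

Call the ends of $Q_u$ *ticks*. Number the ticks of $Q_v$ as $0,\dots,N$. By Lemma 8, $1\le N\le N^*=2^{O(K)}$.

For $u\le j\le v$, every end of $Q_j$ is a tick. Let $r_j$ be the number of the tick at position $|Q_j|$, so that $0=r_u<\dots<r_v=N$. For a token $a$ of level $j$, let $f_a\in(r_j,N]$ be the tick that ends the last $Q_j$-piece of $Q_v$ equal to $a$.

The *width* of a substring $X$ between two ticks is the difference of their numbers. It depends only on $X$, because $X$ is preceded by $Q_u$. The *level-$j$ name* of $X$ is the pair
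$$\big(\text{width of }X,\ g_j(\phi(X))\big),$$
where $g_j$ is a short hash with the following property:

> $(*)$ A $Q_j$-piece of $Q_v$ has the name of a level-$j$ token only if it equals that token.

In particular, the tokens of one level have distinct names. We choose $g_j$ from $M$ independent random *candidates*. Section 3.6 shows that a suitable candidate is found with high probability.

We process the text in overlapping *epochs*. A new epoch starts every $N$ ticks and numbers its own ticks $0,\dots,2N-1$. For each $0\le s<N$, it decides whether $Q_v$ ends at its tick $s+N$. These decisions cover all occurrences, and at most two epochs are active at once. We describe one epoch.

Let $A_u$ be the set of all its ticks. For $j=u,\dots,v-1$, define the following online.

- A *level-$j$ segment* is the text between consecutive members of $A_j$.
- A segment with the name of a level-$j$ token $a$ is a *claim for $a$*. The claim is made at the tick where the segment ends, and its *value* is the segment's fingerprint. It is *true* if the segment equals $a$.
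- A tick of $A_j$ belongs to $A_{j+1}$ if the most recent level-$j$ segments are claims for the terms of $\Delta_j$, in order.

At each level it suffices to keep one running fingerprint, the latest tick of $A_j$, and the last $M+1$ runs of segment labels. A label is either a token or "no claim".

**Lemma 10.** Fix $s$. Call a level-$j$ claim *relevant* if it is made at a tick in $(s+r_j,\ s+N]$.

(i) If $s+N\in A_v$ and all relevant claims are true, then $Q_v$ ends at tick $s+N$.

(ii) If $Q_v$ ends at tick $s+N$, then $s+N\in A_v$ and all relevant claims are true. Moreover, for each token $a$, the last claim for $a$ up to that tick is made at $s+f_a$.

*Proof.* (i) Names include widths. So $s+r_{j+1}\in A_{j+1}$ implies that $s+r_j\in A_j$, and that relevant claims spelling $\Delta_j$ tile the text between these two ticks. Apply this for $j=v-1,\dots,u$. Since the claims are true, the text between ticks $s$ and $s+N$ is $\Delta_u\cdots\Delta_{v-1}$. It is preceded by $Q_u$, so $Q_v$ occurs.

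(ii) We show by induction on $j$ that, within $[s+r_j,s+N]$, the set $A_j$ consists exactly of the ends of $Q_j$. This is clear for $j=u$.

Suppose it holds for some $j<v$. Then the level-$j$ segments ending in $(s+r_j,s+N]$ are exactly the $Q_j$-pieces of $Q_v$. By $(*)$, such a segment is a claim for $a$ if and only if it equals $a$. This proves the assertions about level-$j$ claims.

Now let $e\in[s+r_{j+1},s+N]$. The interval $[e-(r_{j+1}-r_j),\,e]$ lies within $[s+r_j,s+N]$. Both "$e\in A_{j+1}$" and "$Q_{j+1}$ ends at $e$" say that this interval is tiled by pieces spelling $\Delta_j$. This completes the induction. ∎

### 3.4 Recording changes

It remains to decide whether all relevant claims are true. We do this by locating the places where successive claims for a token disagree, and then checking the last claim for each token.

A *change* is a pair $(a,t)$ such that a claim for $a$ is made at tick $t$ and the next claim for $a$ has a different value. It comes into existence when that next claim is made.

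Put $D=M(M+2)$. Encode the pairs $(a,t)$ as distinct nonzero field elements $\alpha_{a,t}$, and write $\mathbf v_{a,t}=\mathbf v(\alpha_{a,t})$. We maintain a vector $S\in\mathbb F^{2D}$, initially zero, and the tick $t_a$ of the latest claim for each token $a$.

Every token starts the epoch *light* and may become *heavy*. When a claim for $a$ with value $y$ is made at tick $t$, we apply these rules in order and then set $t_a=t$.

1. If $a$ is heavy, compare $y$ with its stored value. If they differ, record $(a,t_a)$ as the latest change of $a$. Store $y$.
2. If $a$ is light and has an earlier claim, subtract $y\,\mathbf v_{a,t_a}$ from $S$. Apply the stored short hash of $a$ to $y$. If the result differs from the stored result, make $a$ heavy and store $y$ in full.
3. If $a$ is still light, add $y\,\mathbf v_{a,t}$ to $S$. Draw a fresh short hash for $a$, and store it together with its result on $y$.

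Let $\mathcal C$ be the set of changes whose second claim is handled by rule 2. All other changes are seen exactly by rule 1. Write $y_{a,t}$ for the value of a claim and $y^+_{a,t}$ for the value of the next claim for $a$. The updates telescope to
$$S=\sum_{(a,t)\in\mathcal C}\big(y_{a,t}-y^+_{a,t}\big)\mathbf v_{a,t}\ +\sum_{a\text{ light and claimed}}y_{a,t_a}\mathbf v_{a,t_a}. \tag{4}$$

**Lemma 11.** Except with probability $2n^{-C/2}$, at most $M(M+1)$ tokens become heavy during the epoch and $|\mathcal C|\le D$.

*Proof.* Call level $j$ *bad* if $g(\phi(X))=g(\phi(a))$ for some candidate $g$ of that level, some level-$j$ token $a$, and some substring $X\ne a$ between two ticks of the epoch. A level is bad with probability at most $M(M+1)(2N)^22^{-b}$, independently of the other levels. Since $K=o(b)$, the probability that at least $M$ levels are bad is at most
$$\big(KM(M+1)(2N)^2\,2^{-b}\big)^M\le2^{-bM/2}\le n^{-C/2}.$$
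A heavy token has two claims with different values. One of them is false, so its level is bad. This bounds the number of heavy tokens.

Each change in $\mathcal C$ either makes its token heavy or is missed by a fresh hash. The sequence of claims does not depend on the fresh hashes, and it has at most $2NK$ members. Attach an independent fresh hash to every claim, whether or not it is used. Then at least $M$ changes are missed with probability at most
$$(2NK\,2^{-b})^M\le n^{-C/2}.$$
Outside these two events, $|\mathcal C|\le M(M+1)+M=D$. ∎

If too many tokens become heavy, the epoch gives up. The space bound therefore holds in every execution.

### 3.5 Removing the last claims and deciding

To decode (4) we must subtract its second sum, although we have not stored the values in it. We can do so because, in a true occurrence, the last claims arrive on a known schedule.

Number the tokens of the block $1,2,\dots$. Choose an independent uniform $\gamma\in\mathbb F$, and store
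$$G^*=\sum_a\gamma^a\phi(a).$$
Let $a^*$ be a token minimizing $f_a$. We maintain a guess $s'$, initially undefined, and accumulators $S'\in\mathbb F^{2D}$ and $G\in\mathbb F$. At each tick $t$, after applying rules 1–3 to all its claims, we do the following.

- If a claim for $a^*$ is made at $t$, reset $s'=t-f_{a^*}$, $S'=0$ and $G=0$.
- Then consider each claim made at $t$, say for $a$ with value $y$, such that $t=s'+f_a$. Add $\gamma^ay$ to $G$. If $a$ is light, also add $y\,\mathbf v_{a,t}$ to $S'$.

At tick $s+N$ we report $Q_v$ if and only if all three conditions hold:

- **(A1)** $s+N\in A_v$, and $t_a=s+f_a$ for every token $a$.
- **(A2)** $G=G^*$.
- **(A3)** There is no change $(a,t)$ with $t>s+r_j$, where $j$ is the level of $a$.

*Correctness.* If (A1) fails, there is no occurrence, by Lemma 10(ii). So suppose (A1) holds.

The last reset happened at tick $s+f_{a^*}$ and set $s'=s$. By the choice of $a^*$, no token had its last claim before that tick. The accumulators have therefore processed exactly the last claim of each token. A token's status cannot change after its last claim, so $S'$ equals the second sum in (4).

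By Lemma 11, decoding $S-S'$ gives $\mathcal C$. Together with the records of rule 1, this gives the latest change of every token. So we can evaluate (A3).

The claims do not depend on $\gamma$. Hence, except with probability $K(M+1)/|\mathbb F|$, condition (A2) holds exactly when the last claim for every token is true. These last claims are relevant, and (A3) says that all relevant claims for a token have the same value. So (A2) and (A3) together hold exactly when all relevant claims are true. By Lemma 10 the answer is correct. A union bound over epochs and ticks gives the error probability in Proposition 9.

*Space.* Each level stores one running fingerprint and $O(M)$ items of $O(b+K)$ bits. These items are names, short hashes, tick numbers and runs of labels, including those of $\Delta_j$. This is $O(1)$ words per level. The accumulators, the heavy tokens and the decoder take $O(M^2)$ words per block. This proves Proposition 9. ∎

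### 3.6 Reading the pattern in one pass

We process $P$ as if it were text. Let $Q_j$ be the longest prefix identified so far. The lower levels report its ends, and level $j$ records the runs of its piece fingerprints, starting at position $|Q_j|$.

When the first piece of run $M+1$ is completed, the prefix read so far is $Q_{j+1}$. The record is then both the stored data and the current state of the exact step for level $j$. When $P$ ends, the top level holds the encoding of $\Delta_H$ and the fingerprint of the tail $F$.

To save space, we convert class $i$ to a block at position $p_i=2^{(i+1)K}$ of $P$, or at the end of $P$ if that comes first. Until then its levels run as exact steps, and we collect two further kinds of data.

- **Tick data.** We count ticks and record the numbers $r_j$. For each token we keep its width and the tick of the latest piece equal to it. We copy these latest ticks whenever a new prefix of class $i$ is identified. The final copy gives the numbers $f_a$.
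- **Name functions.** At each level, we discard any candidate under which a newly completed piece collides with a different known token. The tokens are the first distinct pieces of their level, so every pair of a piece and a token gets tested. Any surviving candidate therefore satisfies $(*)$.

By Lemma 8(ii), each level sees at most $N^*$ pieces before the conversion. So all $M$ of its candidates are discarded with probability at most
$$\big(N^*(M+1)2^{-b}\big)^M\le n^{-C/2}.$$

At position $p_i$ we compute the names and $G^*$ from the token fingerprints, and start the block matcher. It detects every occurrence of $Q_v$ that starts after $p_i$. Since $|Q_v|<p_i$, it can take over at position $2p_i$, and we then delete the exact steps of the block.

Because $2p_i<p_{i+1}$, at most two classes are held in uncompressed form at any time. This costs $O(KM)=o(\log m/\log\log m)$ extra words. At the end of $P$ we finish any pending conversions and reset all matchers for the text.

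To bound the total error, analyze each block when it is given its true ticks, which depend only on $P$ and $T$. If no block fails in that setting, then by induction on position and level the actual execution is the same. A union bound gives error at most $n^{-c}$ for large enough $C$. Every operation takes $\operatorname{polylog} n$ time. This proves Theorem 3. ∎

In the range of Theorem 1 we have $\log\log n=\Theta(\log\log m)$. So Theorem 1 follows from Theorem 3 and Theorem 2(a) with $\delta=1/n$.

## 4. Longest palindromes

Let $L$ be the length of the longest palindrome in the stream. The output must lie in $[L-E,\,L]$ or in $[L/(1+\varepsilon),\,L]$, respectively.

The upper bounds in Theorem 4 are known. One can store the input, or use the algorithms of [GMSU16]. In the stated ranges these take $O(n/E)$ words and $O(\log n/\log(1+\varepsilon))$ words. We prove the lower bounds by an augmented-indexing argument in the style of [JW13].

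Let $d=\lceil\log_q n\rceil$. Suppose we have integers $7\log n\le r_0<\dots<r_k\le n/2$ with $r_i-r_{i-1}\ge d$, such that any valid output distinguishes
$$L\ge2r_i\quad\text{from}\quad L<2(r_{i-1}+d).$$
We show that the algorithm needs $\Omega(k\log n)$ bits.

Begin the stream with a uniformly random string $X_k\cdots X_1X_0$, where $|X_i\cdots X_0|=r_i$. Let $\mu$ be the resulting state and let $\omega$ be the coins. Fix $i\ge1$ and a string $Y$ of length $|X_i|$. Continue the stream with the reversal of $YX_{i-1}\cdots X_0$, and then with fresh uniform letters up to length $n$.

If $Y=X_i$, then $L\ge2r_i$.

Suppose instead that $Y$ is uniform and independent. The palindrome centered just after $X_0$ reaches length $2(r_{i-1}+d)$ with probability $q^{-d}\le1/n$.

A palindrome of that length around any other center imposes at least $6\log n$ equalities. Each equality joins two different independent letters, and each letter takes part in at most two equalities. The equalities thus form paths and cycles without loops, so at least half of them are independent. They all hold with probability at most $n^{-3}$. Summing over centers gives $\Pr[L\ge2(r_{i-1}+d)]\le2/n$.

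So there is a test on $(\omega,\mu,X_{<i},Y)$ that accepts with probability at least $1-1/n$ when $Y=X_i$, and at most $3/n$ when $Y$ is independent. By (1),
$$I(\mu;X_i\mid X_{<i},\omega)\ge(1-1/n)\log(n/3)-1.$$
Summing over $i$ gives $\Omega(k\log n)$ bits. It remains to choose the $r_i$.

*Additive error.* Take $r_0=\lceil7\log n\rceil$ and $r_i=r_{i-1}+\lceil E/2\rceil+d$. We can take $k=\Omega(n/(E+d))$. Since $(\log n)/d=\Theta(\log q)$, the bound is $\Omega(\min\{n\log q,(n/E)\log n\})$.

*Multiplicative error.* Take $r_0=\lceil7(1+1/\varepsilon)\log n\rceil$ and $r_i=\lceil(1+\varepsilon)(r_{i-1}+d)\rceil$. Then $r_i\le(1+\varepsilon)^2r_{i-1}$. In the stated range of $\varepsilon$ we can therefore take $k=\Omega(\log n/\log(1+\varepsilon))$. This proves Theorem 4. ∎

## 5. Remaining questions

Our algorithm has two-sided error and polylogarithmic time per symbol. We do not know whether the same space is possible in real time, or without ever missing an occurrence, as in [BG14]. Our pattern-matching bounds also leave a gap in two regimes: when $n$ is more than quasi-polynomial in $m$, and when constant error is allowed on texts of length $m^{1+o(1)}$.
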